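# Minimal mass blow-up at a curved boundary for the nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing mass-critical Schrödinger equation on a smooth bounded domain of $\mathbb R^d$, $d\ge2$, with a Neumann or Robin boundary condition. No solution blows up if its mass is below half that of the Euclidean ground state. We construct solutions with exactly this mass which blow up in finite time, at any boundary point where an explicit combination of the mean curvature and the Robin coefficient is positive. Their speed is $|t|^{-2/3}$, and we prove that no slower speed occurs at this mass. For the Neumann condition, this determines the critical mass of every smooth bounded domain and confirms a conjecture made by Banica in 2004.

## 1. Introduction

### 1.1. Setting and main results

Let $d\ge2$ and $p=1+4/d$. Let $\Omega\subset\mathbb R^d$ be a smooth bounded domain with outer normal $\nu$, and let $\gamma\in C^\infty(\partial\Omega,\mathbb R)$. We are concerned with
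$$iu_t+\Delta u+|u|^{p-1}u=0\ \text{ in }\Omega,\qquad \partial_\nu u+\gamma u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
With $\|\cdot\|$ the norm of $L^2(\Omega)$, the energy and the mass are
$$E(u)=\frac12\|\nabla u\|^2+\frac12\int_{\partial\Omega}\gamma|u|^2-\frac1{p+1}\int_\Omega|u|^{p+1},\qquad M(u)=\frac12\|u\|^2.$$
A *solution* is an $H^1$ weak solution whose energy is bounded above (see Section 2.2). If $d=2$, solutions are unique, are continuous in $H^1$ and conserve the energy. A solution *blows up* at $T$ if $\|\nabla u(t)\|\to\infty$ as $t\to T$.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$ on $\mathbb R^d$. Let $\|\cdot\|_+$ be the $L^2$ norm on $\mathbb R^d_+=\{y=(y',y_d):y_d>0\}$. We set
$$M_\star=\tfrac12\|Q\|_+^2,\qquad Q_{\lambda,x_*}(x)=\lambda^{-d/2}Q\Big(\frac{x-x_*}\lambda\Big),\qquad \|v\|_\lambda^2=\lambda^2\|\nabla v\|^2+\|v\|^2.$$
Thus $M_\star$ is half the mass of $Q$ on $\mathbb R^d$. Let $H$ be the sum of the principal curvatures of $\partial\Omega$, positive for a ball. The boundary enters our results through the function
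$$\mathfrak a(x)=\frac{H(x)}{d^2-1}\int_{\mathbb R^{d-1}}|y'|^2|\nabla Q(y',0)|^2dy'-\frac{\gamma(x)}2\int_{\mathbb R^{d-1}}Q(y',0)^2dy',\qquad x\in\partial\Omega.$$

**Theorem 1.1.** *Let $x_0\in\partial\Omega$ satisfy $\mathfrak a(x_0)>0$, and let $E^\star\in\mathbb R$. There exist $t_0<0$ and a solution $u$ of (1.1) on $[t_0,0)$ with*
$$M(u)=M_\star,\qquad E(u(t))\le E^\star,\qquad \lim_{t\to0^-}E(u(t))=E^\star,$$
*such that, for some real function $\theta$,*
$$\lim_{t\to0^-}\big\|u(t)-e^{i\theta(t)}Q_{\ell(t),x_0}\big\|_{\ell(t)}=0,\qquad \ell(t)=\Big(\frac{18\,\mathfrak a(x_0)}{\|yQ\|_+^2}\Big)^{1/3}|t|^{2/3}. \tag{1.2}$$
*In particular $u$ blows up at $t=0$, and $\|\nabla u(t)\|\sim\|\nabla Q\|_+/\ell(t)$. If $d=2$, then $u\in C([t_0,0),H^1(\Omega))$ and $E(u)=E^\star$.*

The next theorem shows that this mass is minimal. It also shows that the speed, including its constant, is the least possible when $x_0$ maximizes $\mathfrak a$.

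**Theorem 1.2.** *Let $u$ be a solution of (1.1) on $[0,T)$, and let $\mathfrak a_{\max}=\max_{\partial\Omega}\mathfrak a$.*

1. *If $M(u)<M_\star$, or if $M(u)=M_\star$ and $\mathfrak a_{\max}<0$, then $u$ is bounded in $H^1(\Omega)$. Initial data with such masses give rise to global solutions.*
2. *If $M(u)=M_\star$ and $\|\nabla u(t_n)\|\to\infty$, then along a subsequence $|u(t_n)|^2\rightharpoonup2M_\star\delta_{x_*}$, where $x_*\in\partial\Omega$ and $\mathfrak a(x_*)\ge0$.*
3. *If $M(u)=M_\star$ and $u$ blows up at $T<\infty$, then*
$$\liminf_{t\to T}\,(T-t)^{2/3}\|\nabla u(t)\|\ge\|\nabla Q\|_+\Big(\frac{\|yQ\|_+^2}{18\,\mathfrak a_{\max}}\Big)^{1/3}.$$
*The right-hand side is $+\infty$ if $\mathfrak a_{\max}=0$.*

**Corollary 1.3.** *Let $\gamma=0$. On every smooth bounded domain, $M_\star$ is the least mass of a blow-up solution, and it is attained by solutions blowing up on the boundary. Moreover, if $d=2$, the inequality*
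$$\|v\|_{L^4}^4\le\mathsf A\|v\|^2\big(\|\nabla v\|^2+\mathsf B\|v\|^2\big),\qquad v\in H^1(\Omega), \tag{1.3}$$
*holds for some $\mathsf B$ if and only if $\mathsf A>4/\|Q\|^2_{L^2(\mathbb R^2)}$.*

We do not decide whether blow-up occurs at zeros of $\mathfrak a$, and we do not classify the solutions of mass $M_\star$. For $d\ge3$ we make no claim about uniqueness for the Cauchy problem.

### 1.2. The whole space and the half-space

Weinstein [20] found the sharp Gagliardo–Nirenberg inequality on $\mathbb R^d$. By even reflection it gives
$$\frac1{p+1}\int_{\mathbb R^d_+}|v|^{p+1}\le\frac12\Big(\frac{\|v\|_+}{\|Q\|_+}\Big)^{4/d}\|\nabla v\|_+^2. \tag{1.4}$$
By [8, 20], equality holds only for multiples of dilates of $Q$ centered on $\partial\mathbb R^d_+$. On $\mathbb R^d$, minimal mass blow-up is given by the pseudo-conformal transform of $e^{it}Q$. It has speed $|t|^{-1}$ and is unique up to symmetries [13]. Its restriction to $\mathbb R^d_+$ solves the Neumann problem and has mass $M_\star$.

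### 1.3. Minimal mass blow-up solutions

Without the pseudo-conformal symmetry, minimal mass solutions have to be constructed. Raphaël and Szeftel [18] did so for an inhomogeneous nonlinearity. They integrated backward from a refined profile and passed to the limit as in Merle [12]. Le Coz, Martel and Raphaël [9] expanded the profile to arbitrary order and showed that a subcritical focusing term changes the speed. Singular potentials were considered by Matsui [11] and by Tang and Xu [19].

Closest to our work is that of Genoud, Le Coz and Royer [6]. They obtained the speed $|t|^{-2/3}$ for radial solutions on a star graph with an attractive Dirac condition. This amounts to a Robin problem on the half-line, where there is no curvature and the bubble does not move. Blow-up inside an edge was recently obtained in [3].

### 1.4. Bounded domains

For the Dirichlet problem, Burq, Gérard and Tzvetkov [4] produced blow-up at any interior point of a plane domain by cutting off the pseudo-conformal solution. See also Godet [7] for several points, and Planchon and Raphaël [17] for the log-log regime.

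Banica discussed the Neumann problem in the last remark of the introduction of [1]. She observed that the method of [4] gives blow-up with mass $M_\star$ at a point near which the boundary is a straight line. She conjectured that $M_\star$ is the critical mass for blow-up on the boundary of a bounded plane domain, and noted that the best constant in (1.3) was unknown. Corollary 1.3 answers both questions for smooth domains. We know of no earlier construction of minimal mass Neumann blow-up at a curved boundary point.

The role of $H$ is classical for the stationary problem, and the curvature term in $\mathfrak a$ is that of Ni and Takagi [14]. Standing waves of prescribed mass concentrating on the boundary are built in [16], at nondegenerate critical points of $H$. Theorem 1.1 requires no criticality: blow-up occurs at *every* boundary point of a Neumann domain with $H>0$.

### 1.5. Main novelty of the construction

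At scale $\lambda$, a curved boundary perturbs the rescaled equation by a term of order $\lambda$. This is too large for the cut-off method, and it changes the speed. We take from [6] the idea of building a profile that belongs, at every time, to the varying domain of the rescaled Laplacian. We also use the expansion in $(b,\lambda)$ and the model dynamical system of [6, 9]. Here the rescaled metric and boundary condition depend on the scale and on a center that slides along $\partial\Omega$. An explicit map sends Neumann functions on the half-space into the varying domain.

Two further changes are made. First, we fix the mass of the profile at each order, which forces the solvability condition at the next order. Second, we use no virial or Morawetz functional, and we modulate only the phase of the solution. The error is controlled by the conservation laws and finitely many scalar products. This is why the argument works in all dimensions, without Strichartz estimates.

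### 1.6. Organization and notation

Section 2 states four propositions and deduces Theorem 1.1 from them. Section 3 treats the Cauchy problem and Section 4 the linearized operators. The profile is built in Section 5 and the error is estimated in Section 6. Section 7 proves Theorem 1.2 and Corollary 1.3. Appendix A deals with the dynamical system.

The real inner products of $L^2(\Omega)$ and $L^2(\mathbb R^d_+)$ are $(\cdot,\cdot)$ and $(\cdot,\cdot)_+$. The $H^1$ duality is $\langle\cdot,\cdot\rangle$, and $\|\cdot\|_{\lambda,\star}$ is the norm dual to $\|\cdot\|_\lambda$. We write $\Lambda=\frac d2+y\cdot\nabla$. Unless stated otherwise, the index $j$ runs over $1,\dots,d-1$.

## 2. Outline of the proof

### 2.1. Functional setting

For $\zeta\in\mathbb C$, let $F(\zeta)=|\zeta|^{p+1}/(p+1)$ and $f(\zeta)=|\zeta|^{p-1}\zeta$. The Robin Laplacian is selfadjoint on
$$D_\gamma=\{v\in H^2(\Omega):\partial_\nu v+\gamma v=0\}.$$
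Equation (1.1) reads $iu_t=E'(u)$. We set $S_\lambda=\lambda^2E+M$. For $\lambda\le1$, the trace and Gagliardo–Nirenberg inequalities give
$$\lambda\|v\|^2_{L^2(\partial\Omega)}\lesssim\|v\|_\lambda^2,\qquad \lambda^2\|v\|_{L^{p+1}}^{p+1}\lesssim\|v\|_\lambda^{p+1}. \tag{2.1}$$

We also need a truncated equation. Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $A\ge1$, set $F_A(\zeta)=\chi_0(|\zeta|/A)F(\zeta)$ and $f_A=\nabla F_A$. Let $E_A\ge E$ be the corresponding energy. Uniformly in $A$,
$$|d^kf_A(\zeta)|\lesssim|\zeta|^{p-k},\qquad k=0,1,2. \tag{2.2}$$
Let $\sigma=\min\{1,4/d\}$. By (2.1), (2.2) and Hölder's inequality, $S_\lambda''$ is bounded on $\|\cdot\|_\lambda$-bounded sets, and on such sets
$$\|(S''_\lambda(v)-S''_\lambda(\tilde v))w\|_{\lambda,\star}\lesssim\|v-\tilde v\|_\lambda^\sigma\|w\|_\lambda. \tag{2.3}$$
This holds with or without truncation, uniformly in $\lambda\le1$ and $A$.

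### 2.2. Cauchy problem

A solution on an interval $I$ is a function
$$u\in L^\infty_{\rm loc}(I,H^1)\cap W^{1,\infty}_{\rm loc}(I,(H^1)^\star)$$
such that $iu_t=E'(u)$ and $\sup_IE(u(t))<\infty$. It is weakly continuous in $H^1$ and continuous in $L^2\cap L^{p+1}$, and its mass is constant.

**Proposition 2.1.** *For $u_0\in H^1(\Omega)$ there is a solution on $[-\tau,\tau]$ with $u(0)=u_0$ and $E(u(t))\le E(u_0)$, where $\tau>0$ depends only on a bound for $\|u_0\|_{H^1}$. If $d=2$, solutions are determined by their initial data, are continuous in $H^1$ and have constant energy.*

### 2.3. Change of variables

Fix $x_0\in\partial\Omega$ with $\mathfrak a(x_0)>0$, and set
$$\alpha=4\,\mathfrak a(x_0)/\|yQ\|_+^2.$$
Near $x_0$ we use Fermi coordinates $z=(z',z_d)$. Here $z_d$ is the distance to $\partial\Omega$, and $z'$ are normal coordinates on $\partial\Omega$ centered at $x_0$, along principal directions with curvatures $\kappa_j$. Then $dx=(1+O(|z|))dz$, the boundary condition becomes $\partial_du=\gamma u$, and
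$$\Delta_x=\Delta_z+\sum_{j,k<d}c_{jk}(z)\partial_j\partial_k+\sum_{k\le d}c_k(z)\partial_k,$$
$$c_{jk}=2\kappa_j\delta_{jk}z_d+O(|z|^2),\qquad c_k=-H(x_0)\delta_{kd}+O(|z|). \tag{2.4}$$

Our parameters are $q=(\lambda,b,\xi,\beta)$, where $\lambda>0$, $b\in\mathbb R$ and $\xi,\beta\in\mathbb R^{d-1}\times\{0\}$. We give *weight* 2 to $\lambda$ and $\xi$, and weight 1 to $b$ and $\beta$. The associated dilation is
$$\delta_\varepsilon q=(\varepsilon^2\lambda,\varepsilon b,\varepsilon^2\xi,\varepsilon\beta).$$

Let $\mathcal Y$ be the space of smooth functions on $\overline{\mathbb R^d_+}$ each of whose derivatives is $O(\langle y\rangle^NQ)$ for some $N$. Let $\mathcal Y_0$ be the subspace defined by $\partial_dg=0$ on $\{y_d=0\}$. Let $\chi(z)$ be a radial cut-off, supported in the chart and equal to 1 near 0. For $g\in\mathcal Y$ we define
$$Z_q[g](x)=\lambda^{-d/2}\chi(z)\big(1+\gamma(z')z_d\big)e^{i\phi(y)}g(y),\qquad y=\frac{z-\xi}\lambda,\quad \phi=\beta\cdot y-\frac b4|y|^2.$$
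The normal derivatives of $\chi$ and $\phi$ vanish on the boundary. Hence, for every $q$,
$$Z_q[\mathcal Y_0]\subset D_\gamma. \tag{2.5}$$

Let $\mu(q)\in\mathbb R$ and $\eta(q)\in\mathbb R^{d-1}\times\{0\}$ be polynomials with no term of weight below 2. The vector field
$$\mathcal D=-b\lambda\,\partial_\lambda+(\mu-b^2)\partial_b+2\lambda\beta\cdot\partial_\xi+(\eta-b\beta)\cdot\partial_\beta$$
raises weights by at least one. Let $P$ be a polynomial in $q$ with coefficients in $\mathcal Y_0$, and set $\mathcal U_q=Z_q[P]$ and $V=(1+\gamma z_d)P$. Where $\chi=1$, direct computation gives
$$\Psi_q:=i\mathcal D\mathcal U_q-S_\lambda'(\mathcal U_q)=\lambda^{-d/2}e^{i\phi}\mathcal N,\qquad \mathcal N=\mathcal TV+f(V), \tag{2.6}$$
where
$$\mathcal T=i\mathcal D+\Delta_y-1+\mu\frac{|y|^2}4-\eta\cdot y+|\beta|^2+e^{-i\phi}\Big(\sum c_{jk}\partial_{y_j}\partial_{y_k}+\lambda\sum c_k\partial_{y_k}\Big)e^{i\phi}.$$
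The field $\mathcal D$ acts at fixed $x$ on $\mathcal U_q$, and at fixed $y$ on $V$. The coefficients are evaluated at $z=\xi+\lambda y$. By (2.5), $\Psi_q$ contains no distribution supported on $\partial\Omega$, and it belongs to $H^1(\Omega)$.

### 2.4. Blow-up profile

**Proposition 2.2 (Approximate profile).** *For $n\ge2$ there are homogeneous polynomials $P_n,\mu_n,\eta_n$ of weight $n$, with $P_n$ valued in $\mathcal Y_0$, $\mu_2=\alpha\lambda$ and $\eta_2=0$, which have the following property. Fix $K\ge3$ and set*
$$P=Q+\sum_{n=2}^KP_n,\qquad \mu=\sum_{n=2}^K\mu_n,\qquad \eta=\sum_{n=2}^K\eta_n.$$
*There is a polynomial $\mathcal E=\sum_{n=2}^K\mathcal E_n$, with $\mathcal E_n$ of weight $n$ and*
$$\mathcal E_2=\tfrac18\|yQ\|_+^2(b^2-2\alpha\lambda)+M_\star|\beta|^2, \tag{2.7}$$
*such that, for $q=\delta_\varepsilon X$ with $X$ in a compact subset of $\{\lambda>0\}$,*
$$\|\Psi_q\|_\lambda+|M(\mathcal U_q)-M_\star|+|\lambda^2E(\mathcal U_q)-\mathcal E|+|(\mathcal D+2b)\mathcal E|=O(\varepsilon^{K+1}). \tag{2.8}$$

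### 2.5. Modulation parameters

To leading order, the flow of $\mathcal D$ in $(\lambda,b)$ is the model system $\lambda_s=-b\lambda$, $b_s+b^2=\alpha\lambda$ of [6]. It has the solution $\lambda=2/(\alpha s^2)$, $b=2/s$.

**Proposition 2.3.** *Let $K\ge3$ and $E^\star\in\mathbb R$. There is a smooth path $q(s)$, defined for large $s$, such that $\mathcal E(q)=E^\star\lambda^2$, $\ \delta_sq(s)\to(2/\alpha,2,0,0)$ as $s\to\infty$, and*
$$\lambda_s=\mathcal D\lambda,\qquad \xi_s=\mathcal D\xi,\qquad \beta_s=\mathcal D\beta,\qquad b_s=\mathcal Db+O(s^{-K}).$$

Set $U(s)=\mathcal U_{q(s)}$, $\ \Psi=iU_s-S'_\lambda(U)$ and $t(s)=-\int_s^\infty\lambda^2$. Since $\|\partial_b\mathcal U_q\|_\lambda$ is bounded, the last two propositions give
$$\|\Psi\|_\lambda=O(s^{-K}),\qquad M(U)=M_\star+O(s^{-K-1}),\qquad E(U)=E^\star+O(s^{3-K}). \tag{2.9}$$

### 2.6. Proof of the main theorem

**Proposition 2.4 (Uniform estimates).** *There exist $m\ge6$, $K=m+3$, $s_0$ and $C$ with the following property. Let $s_1>s_0$ and $A\ge2\sup_{[s_0,s_1]}\|U\|_{L^\infty}$. The solution of $iu_t=E_A'(u)$ with $u(t(s_1))=e^{is_1}U(s_1)$ satisfies*
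$$\|u(t(s))-e^{is}U(s)\|_{\lambda(s)}\le Cs^{1-m},\qquad s\in[s_0,s_1]. \tag{2.10}$$

*Proof of Theorem 1.1, assuming Propositions 2.1–2.4.* Take $s_n\to\infty$ and admissible levels $A_n\to\infty$. Let $u_n$ be the corresponding solutions, and set $t_0=t(s_0)$. By (2.10), the sequence $(u_n)$ is eventually bounded in $H^1$ on each compact subset of $[t_0,0)$. Moreover $E_{A_n}(u_n)=E(U(s_n))\to E^\star$.

Lemma 3.1 below and a diagonal extraction yield a solution $u$ on $[t_0,0)$ with $E(u(t))\le E^\star$. By weak lower semicontinuity, $u$ satisfies (2.10) for all $s\ge s_0$. With (2.9), this gives $M(u)=M_\star$ and
$$E(u(t(s)))=E(U(s))+O(\lambda^{-2}s^{1-m})\to E^\star.$$
We have $\lambda\sim2/(\alpha s^2)$ and $|t|\sim4/(3\alpha^2s^3)$. Hence $\lambda^3\sim\frac92\alpha t^2=\ell(t)^3$. Since $b$, $\beta$ and $\xi/\lambda$ tend to 0, we also have $\|U-Q_{\lambda,x_0}\|_\lambda\to0$. This proves (1.2). The assertion for $d=2$ follows from Proposition 2.1. ∎

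## 3. Cauchy problem

### 3.1. Local existence

The map $f_A$ is globally Lipschitz and gauge invariant. By [5, Theorem 3.3.1], the equation $iu_t=E'_A(u)$ therefore has a unique global solution in $C(\mathbb R,H^1)$ for each $H^1$ datum, and this solution conserves $M$ and $E_A$. For data in $D_\gamma$, it belongs to $C(\mathbb R,D_\gamma)\cap C^1(\mathbb R,L^2)$.

**Lemma 3.1.** *Let $A_n\to\infty$, and let $u_n$ solve $iu_t=E_{A_n}'(u)$. Suppose that $(u_n)$ is bounded in $L^\infty(I,H^1)$, with $I$ compact. Then a subsequence converges in $C(I,L^2)$ to a solution $u$ of (1.1), and $E(u(t))\le\limsup E_{A_n}(u_n)$.*

*Proof.* By (2.2), $\partial_tu_n$ is bounded in $(H^1)^\star$. The theorems of Ascoli and Rellich give a subsequence converging in $C(I,L^2\cap L^{p+1})$. Then $f_{A_n}(u_n)\to f(u)$ in $L^{(p+1)/p}$ at each time, so $u$ solves the equation. Finally, $E\le E_{A_n}$ and $E$ is weakly lower semicontinuous. ∎

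*Proof of Proposition 2.1.* The argument is standard [5, Chapter 3]. Let $u_A$ solve the truncated equation with datum $u_0$. As long as $\|u_A\|_{H^1}\le\|u_0\|_{H^1}+1$, we have $\|u_A(t)-u_0\|\lesssim|t|^{1/2}$. On $H^1$-bounded sets, the boundary and nonlinear terms of $E_A$ are Hölder continuous for the $L^2$ norm, uniformly in $A$. Conservation of $E_A$ thus preserves the bound for a time $\tau$ independent of $A$. Lemma 3.1 gives the solution.

For $d=2$ we follow [15]. Recall that $\|v\|_{L^r}\lesssim\sqrt r\|v\|_{H^1}$ for $r\ge2$. If $u,\tilde u$ are solutions with the same datum, Hölder's inequality shows that $Y=\|u-\tilde u\|^2$ satisfies
$$|Y'|\lesssim\int(|u|^2+|\tilde u|^2)|u-\tilde u|^2\lesssim rY^{1-1/r}.$$
So $Y(t)\le(C|t|)^r$ for all $r\ge2$, and $Y=0$ for small times. This proves uniqueness. The energy inequality can now be applied from every time and in both directions, so $E$ is constant. With weak continuity, this gives continuity in $H^1$. ∎

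### 3.2. Global existence

**Lemma 3.2.** *For each $\delta>0$ there is $C_\delta$ such that, for all $v\in H^1(\Omega)$,*
$$\int_\Omega F(v)\le\frac{1+\delta}2\Big(\frac{M(v)}{M_\star}\Big)^{2/d}\big(\|\nabla v\|^2+C_\delta\|v\|^2\big).$$

*Proof.* Suppose first that the support of $v$ has small diameter, depending on $\delta$. Then the inequality holds with $C_\delta=0$. Indeed, if the support meets $\partial\Omega$, flatten the boundary by a nearly isometric map and apply (1.4). Otherwise apply (1.4) to a translate of $v$.

For general $v$, fix a small $r>0$ and an integer $N>d$. Consider the $N$ cubic grids of side $r$ obtained by translating one of them by multiples of $\frac rN(1,\dots,1)$. For each grid, let $\Sigma$ be the $\frac r{3N}$-neighborhood of its hyperplanes. A point lies in at most $d$ of these $N$ sets. So one of them carries at most the fraction $d/N$ of $\int F(v)$.

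For that grid, take a smooth partition $\sum\chi_k^2=1$, where $\chi_k$ is supported near the $k$-th cube and equals 1 on that cube minus $\Sigma$. Then
$$\Big(1-\frac dN\Big)\int F(v)\le\sum_k\int F(\chi_kv),\qquad \sum_k\|\nabla(\chi_kv)\|^2\le\|\nabla v\|^2+C_{r,N}\|v\|^2.$$
Apply the first case to each $\chi_kv$, use $M(\chi_kv)\le M(v)$, and take $N$ large. ∎

With the trace inequality, it follows that for each $M_0<M_\star$ there are $c,C>0$ such that
$$E(v)\ge c\|\nabla v\|^2-C\qquad\text{whenever }M(v)\le M_0. \tag{3.1}$$

## 4. Linearized operators

### 4.1. Operators on the half-space

Let $L_+=-\Delta+1-pQ^{p-1}$ and $L_-=-\Delta+1-Q^{p-1}$. For real $g_1,g_2$, set $L(g_1+ig_2)=L_+g_1+iL_-g_2$. We use the following facts on $\mathbb R^d$ [8, 21].

- $Q$ is radially decreasing and comparable to $\langle y\rangle^{(1-d)/2}e^{-|y|}$, and each of its derivatives is $O(Q)$.
- $L_-\ge0$ and $\ker L_-=\mathbb RQ$.
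- $L_+\ge0$ on $Q^\perp$, and $\ker L_+=\operatorname{span}(\partial_1Q,\dots,\partial_dQ)$.

Direct computation gives
$$L_+\Lambda Q=-2Q,\qquad L_-(|y|^2Q)=-4\Lambda Q,\qquad L_-(y_jQ)=-2\partial_jQ, \tag{4.1}$$
$$(Q,\Lambda Q)_+=0,\qquad (|y|^2Q,\Lambda Q)_+=-\|yQ\|_+^2,\qquad (y_kQ,\partial_jQ)_+=-M_\star\delta_{jk}\quad(k<d). \tag{4.2}$$

**Lemma 4.1.** *Let $g\in\mathcal Y$ be real. If $(g,\partial_jQ)_+=0$ for all $j<d$, then $L_+h=g$ has a solution $h\in\mathcal Y_0$. If $(g,Q)_+=0$, then $L_-h=g$ has a solution $h\in\mathcal Y_0$.*

*Proof.* The even extension of $g$ is orthogonal to the relevant kernel on $\mathbb R^d$. The Fredholm alternative gives a solution $h\in H^2(\mathbb R^d)$, even in $y_d$. By regularity for the Neumann problem, $h$ is smooth on $\overline{\mathbb R^d_+}$ and tends to 0 at infinity.

For $N\ge0$ and large $r=|y|$, we have $L_\pm(r^{N+1}e^{-r})\ge r^Ne^{-r}$. The maximum principle then gives $h=O(\langle y\rangle^{N+1}e^{-|y|})$ for some $N$. Schauder estimates on unit balls and half-balls give the bounds on the derivatives. ∎

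Let $\rho\in\mathcal Y_0$ solve $L_+\rho=|y|^2Q$. By (4.1) and (4.2),
$$(\rho,Q)_+=\tfrac12\|yQ\|_+^2\neq0. \tag{4.3}$$

Let $\mathcal G$ be either of the families
$$\mathcal G_1=\{Q,\ iQ,\ |y|^2Q,\ y_jQ\},\qquad \mathcal G_2=\{Q,\ iQ,\ \Lambda Q,\ \partial_jQ\}.$$
The form of $L$ on $H^1(\mathbb R^d_+)$ is nonnegative on $Q^\perp$. It vanishes there only if $Lh\in\mathbb RQ$, that is, on $\operatorname{span}(iQ,\Lambda Q,\partial_jQ)$. No nonzero element of this span is orthogonal to $\mathcal G$. Since $L$ is a compact perturbation of $1-\Delta$, it is coercive on $\mathcal G^\perp$. So there are $c_0\in(0,\frac12]$ and $C_0$ such that
$$\langle Lh,h\rangle+C_0\sum_{g\in\mathcal G}(h,g)_+^2\ge2c_0\|h\|^2_{H^1(\mathbb R^d_+)}. \tag{4.4}$$

### 4.2. Operators on the domain

For $x_*\in\partial\Omega$, choose an orthogonal map $\mathcal O$ that sends the inner normal at $x_*$ to $e_d$. For $g\in\mathcal G$, set $g_{\lambda,x_*}(x)=\lambda^{-d/2}g(\mathcal O(x-x_*)/\lambda)$. At $x_0$, we choose $\mathcal O$ to match the Fermi axes.

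**Lemma 4.2.** *Let $B=Q_{\lambda,x_*}$. As $\lambda\to0$, uniformly in $x_*\in\partial\Omega$,*
$$S_\lambda(B)=M_\star-\mathfrak a(x_*)\lambda+O(\lambda^2),\qquad M(B)=M_\star+O(\lambda),\qquad \|S'_\lambda(B)\|_{\lambda,\star}=O(\lambda).$$

*Proof.* After rescaling, $\Omega$ is given near $x_*$ by $y_d>\frac\lambda2\sum\kappa_jy_j^2+O(\lambda^2|y'|^3)$, where now $\kappa_j=\kappa_j(x_*)$. This gives the expansion of $M(B)$. Let $\mathfrak l=\frac12|\nabla Q|^2+\frac12Q^2-F(Q)$, whose integral over $\mathbb R^d_+$ is $M_\star$. Then
$$S_\lambda(B)=M_\star-\frac{\lambda H(x_*)}{2(d-1)}\int_{\mathbb R^{d-1}}|y'|^2\mathfrak l\,dy'+\frac{\lambda\gamma(x_*)}2\int_{\mathbb R^{d-1}}Q^2dy'+O(\lambda^2).$$
In the radial variable, $\mathfrak h=Q'^2-\mathfrak l$ satisfies $\mathfrak h'=-\frac{d-1}rQ'^2$. An integration by parts gives
$$\int_0^\infty r^d\,\mathfrak l\,dr=\frac2{d+1}\int_0^\infty r^dQ'^2dr,$$
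and the first expansion follows.

Since $B$ solves the stationary equation inside $\Omega$,
$$\langle S'_\lambda(B),w\rangle=\lambda^2\operatorname{Re}\int_{\partial\Omega}(\partial_\nu B+\gamma B)\bar w.$$
On $\partial\Omega$ we have $|(x-x_*)\cdot\nu(x)|\lesssim|x-x_*|^2$. Hence $\|\partial_\nu B+\gamma B\|_{L^2(\partial\Omega)}\lesssim\lambda^{-1/2}$, and (2.1) gives the last estimate. ∎

**Lemma 4.3.** *For small $\lambda$, all $x_*\in\partial\Omega$ and all $w\in H^1(\Omega)$,*
$$\langle S''_\lambda(Q_{\lambda,x_*})w,w\rangle+C_0\sum_{g\in\mathcal G}(w,g_{\lambda,x_*})^2\ge c_0\|w\|_\lambda^2.$$

*Proof.* Suppose that this fails for $\lambda_n\to0$, $x_n\in\partial\Omega$ and $w_n$ with $\|w_n\|_{\lambda_n}=1$. Extend $w_n$ to $\mathbb R^d$ by reflection across $\partial\Omega$ and a cut-off, and rescale about $x_n$. A subsequence converges weakly in $H^1(\mathbb R^d)$ to some $h$. The rescaled domains converge to $\mathbb R^d_+$, so $\|h\|_{H^1(\mathbb R^d_+)}\le1$.

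The boundary term tends to 0 by (2.1). The potential term and the scalar products pass to the limit. The left-hand side therefore converges to
$$1-\|h\|^2_{H^1(\mathbb R^d_+)}+\langle Lh,h\rangle+C_0\sum_{g\in\mathcal G}(h,g)_+^2.$$
By (4.4) this is at least $2c_0$, a contradiction. ∎

## 5. Construction of the profile

We prove Proposition 2.2.

*Step 1: expansions.* Let $P,\mu,\eta$ be any polynomials as in Section 2.3, such that $P-Q$ has no term of weight below 2. Let $q=\delta_\varepsilon X$, with $X$ in a compact subset of $\{\lambda>0\}$.

In the region $|y|\le(\log\varepsilon)^2$, for small $\varepsilon$, we have $\chi=1$ and $|V-Q|\le Q/2$. We write $f(V)=Q^pf(V/Q)$ and expand $f$ at the point 1, where it is smooth. We also expand $\phi$ and the coefficients of the chart. For every $k$ we obtain
$$\mathcal N=\sum_{n\le k}\mathcal N_n+O(\varepsilon^{k+1}\langle y\rangle^{N_k}Q),$$
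and the gradient of the remainder obeys a similar bound. Here $\mathcal N_n$ is a homogeneous polynomial of weight $n$ with coefficients in $\mathcal Y$.

Outside this region we only use $f\in C^1$ and the decay of $\mathcal Y$. All contributions to $\|\Psi_q\|_\lambda$, to the mass and to the energy are then $O(\varepsilon^k)$ for every $k$.

In the same way,
$$\mathsf m(q)=M(\mathcal U_q)\qquad\text{and}\qquad \mathsf e(q)=\lambda^2E(\mathcal U_q)$$
have asymptotic expansions in homogeneous polynomials $\mathsf m_n$ and $\mathsf e_n$. Their first derivatives in $X$ are integrals of the same kind, so these expansions can be differentiated once. We always have $\mathcal N_0=\mathcal N_1=0$, $\mathsf m_0=M_\star$ and $\mathsf m_1=0$. Finally, (2.6) and gauge invariance give the exact identities
$$\mathcal D\mathsf m=(i\,\mathcal U_q,\Psi_q),\qquad (\mathcal D+2b)\mathsf e=(i\lambda^2E'(\mathcal U_q),\Psi_q). \tag{5.1}$$

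*Step 2: induction.* Let $n\ge2$. Suppose that the terms of $P,\mu,\eta$ of weight below $n$ have been chosen so that $\mathcal N_k=0$ and $\mathsf m_k=0$ for $1\le k<n$. Take the remaining terms to be zero for the moment.

Since $\mathcal D$ raises weights, $\mathcal D\mathsf m$ has no term of weight $n$. The term of weight $n$ in $(i\,\mathcal U_q,\Psi_q)$ is $(iQ,\mathcal N_n)_+$. So (5.1) gives
$$(\operatorname{Im}\mathcal N_n,Q)_+=0. \tag{5.2}$$

Now add terms $P_n,\mu_n,\eta_n$ of weight $n$. Nothing changes at lower weights. The change in $\mathcal D$ contributes to $\mathcal DV$ only at weights above $n$, because $V-Q$ starts at weight 2. Hence $\mathcal N_n$ and $\mathsf m_n$ become
$$\mathcal N_n-LP_n+\mu_n\frac{|y|^2}4Q-\eta_n\cdot yQ\qquad\text{and}\qquad \mathsf m_n+(P_n,Q)_+.$$
We cancel both, one monomial at a time.

- By (5.2) and Lemma 4.1, we can solve $L_-\operatorname{Im}P_n=\operatorname{Im}\mathcal N_n$ in $\mathcal Y_0$.
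- By (4.2), a unique $\eta_n$ makes $\operatorname{Re}\mathcal N_n-\eta_n\cdot yQ$ orthogonal to all the $\partial_jQ$. Let $h\in\mathcal Y_0$ be a preimage of this function under $L_+$.
- We set $\operatorname{Re}P_n=h+\frac14\mu_n\rho$. By (4.3), a unique $\mu_n$ gives $\mathsf m_n+(P_n,Q)_+=0$.

The construction does not depend on $K$. Stopping at $n=K$ gives the first two bounds in (2.8). The other two follow from (5.1), with $\mathcal E=\sum_{n\le K}\mathsf e_n$.

*Step 3: leading terms.* At the step $n=2$, (2.4) gives
$$\mathcal N_2=|\beta|^2Q+\lambda\Big(2y_d\sum\kappa_j\partial_j^2Q-H(x_0)\partial_dQ-\gamma(x_0)L_+(y_dQ)\Big).$$
This is even in each $y_j$, so $\eta_2=0$.

Let $\mathcal V=e^{-i\phi}\mathcal U_q$, and let $x_*$ be the boundary point with coordinates $\xi$. Then $\|\mathcal V-Q_{\lambda,x_*}\|_\lambda=O(\varepsilon^2)$. By Lemma 4.2,
$$S_\lambda(\mathcal V)=M_\star-\mathfrak a(x_0)\lambda+O(\varepsilon^4).$$
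Since $\operatorname{Im}V=O(\varepsilon^2)$, restoring the phase adds
$$\tfrac12\|Q\nabla\phi\|_+^2+O(\varepsilon^3)=\tfrac18b^2\|yQ\|_+^2+M_\star|\beta|^2+O(\varepsilon^3).$$
As $\mathsf e=S_\lambda(\mathcal U_q)-\mathsf m$, we obtain $\mathsf e_0=\mathsf e_1=0$ and (2.7). The term of weight 3 in $(\mathcal D+2b)\mathcal E$ is $\frac14\|yQ\|_+^2\,b(\mu_2-\alpha\lambda)$. It vanishes by (2.8), so $\mu_2=\alpha\lambda$. ∎

## 6. Uniform estimates

We prove Proposition 2.4. Let $m\ge6$ be an integer with $m\sigma\ge3$, and let $K=m+3$.

In this section, **the constants $C$ do not depend on $m$, $s_1$ or $A$**. All estimates hold for $s\ge s_0$, where $s_0$ may be increased depending on $m$, but not on $s_1$ or $A$. Thus a term that is $O(s^{-k-1})$, with a constant depending on $m$, is at most $s^{-k}$.

We use the truncated energy in $E$ and $S_\lambda$. The truncation does not affect their values or derivatives at $U$. We write $Z=Z_{q(s)}$ and $\mathcal L=S''_\lambda(U)$.

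### 6.1. Bootstrap argument

**Lemma 6.1.** *For fixed $g,h\in\mathcal Y_0$, the following hold.*

1. $\|U-Z[Q]\|_\lambda+|(Z[g],Z[h])-(g,h)_+|\le Cs^{-2}$ *and* $\|U_s\|_\lambda\le Cs^{-1}$.
2. $\|\mathcal LZ[g]-i\partial_sZ[g]-Z[Lg]\|\le Cs^{-2}$.
3. *On $\{|y|\le(\log s)^2\}$ we have $\lambda^2|U|^{p-2}|U_s|\le Cs^{-1}$. On the complement, the $L^{p+1}$ norm of $U_s$ decays faster than any power of $s$.*

*Proof.* We expand as in Section 5, with $\varepsilon=1/s$. Along the path, $\partial_s=\mathcal D+O(s^{-K})\partial_b$. The terms of weight at most 2 involve only $Q$, $P_2$ and $\mu_2$, and $\delta_sq(s)$ has a limit independent of $K$. So the leading constants do not depend on $m$. This gives item 1.

For item 2, (2.5) shows that $\mathcal LZ[g]$ has no boundary term. The computation leading to (2.6) gives, where $\chi=1$,
$$i\mathcal DZ[g]-\mathcal LZ[g]=\lambda^{-d/2}e^{i\phi}\big(\mathcal T+df(V)\big)\big((1+\gamma z_d)g\big).$$
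The last expression in parentheses, with its operator applied, equals $-Lg$ plus terms of weight at least 2.

For item 3, in the inner region we have $\lambda^2|U|^{p-1}\le CQ^{p-1}$ and
$$|U_s|/|U|\le Cs^{-1}\langle y\rangle+O(s^{-2}\langle y\rangle^N).$$
The factor $Q^{p-1}$ absorbs the powers of $\langle y\rangle$. The outer estimate follows from the decay of $\mathcal Y$. ∎

Let $u$ be as in Proposition 2.4, viewed as a function of $s$. It belongs to $C(D_\gamma)\cap C^1(L^2)$. As long as $\int u\bar U\ne0$, let $\vartheta(s)$ be the continuous argument of $e^{-is}\int u\bar U$ with $\vartheta(s_1)=0$. Set
$$v=e^{-i(s+\vartheta)}u,\qquad w=v-U,\qquad \omega=\vartheta_s.$$
Then $(w,iU)=0$ and $w(s_1)=0$. Moreover,
$$iv_s=S_\lambda'(v)+\omega v,\qquad iw_s=\mathcal Lw-R+\omega v-\Psi, \tag{6.1}$$
where $R=\lambda^2\big(f_A(U+w)-f(U)-df(U)w\big)$.

Let $[s_\star,s_1]\subset[s_0,s_1]$ be the largest interval on which $\vartheta$ is defined and
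$$\|w\|_\lambda\le s^{-m}. \tag{6.2}$$
On this interval $|\int u\bar U|=(v,U)\ge M_\star$. So it suffices to improve (6.2) in order to get $s_\star=s_0$. By (2.3) and (2.9),
$$\|R\|_{\lambda,\star}\le Cs^{-m-3},\qquad \|\Psi\|_\lambda\le s^{-m-2}. \tag{6.3}$$

### 6.2. Modulation estimates

Set $a_g=(w,Z[g])$.

**Lemma 6.2.** *On $[s_\star,s_1]$ we have $|\omega|\le Cs^{-m}$ and*
$$|a_Q|+|a_{iQ}|\le Cs^{-m-2},\qquad |a_{|y|^2Q}|+|a_{y_jQ}|\le\frac Cm\,s^{-m}.$$

*Proof.* Differentiating $(w,iU)=0$ and using (6.1), we get
$$\omega(v,U)=(w,iU_s)-\langle\mathcal Lw-R-\Psi,U\rangle.$$
This gives the bound on $\omega$.

By conservation of mass and (2.9),
$$|(w,U)|=|M(U(s_1))-M(U(s))-M(w)|\le s^{-m-2}.$$
Together with $(w,iU)=0$ and Lemma 6.1(1), this bounds $a_Q$ and $a_{iQ}$.

Let $g$ be one of $i\Lambda Q$, $i\partial_jQ$, $|y|^2Q$, $y_jQ$. Then $ig\in\mathcal Y_0$ and $(Q,ig)_+=0$, so $|(v,Z[ig])|\le Cs^{-2}$. By (6.1),
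$$\frac{da_g}{ds}=\big(w,\mathcal LZ[ig]-i\partial_sZ[ig]\big)+\omega(v,Z[ig])-\langle R+\Psi,Z[ig]\rangle.$$
Lemma 6.1(2) and (6.3) give $|\frac d{ds}a_g-a_{L(ig)}|\le Cs^{-m-2}$. By (4.1), this means that
$$\frac{da_{i\Lambda Q}}{ds}-2a_Q,\qquad \frac{da_{i\partial_jQ}}{ds},\qquad \frac{da_{|y|^2Q}}{ds}+4a_{i\Lambda Q},\qquad \frac{da_{y_jQ}}{ds}+2a_{i\partial_jQ}$$
are all bounded by $Cs^{-m-2}$. All the $a_g$ vanish at $s_1$. Integrating the first two relations gives $|a_{i\Lambda Q}|+|a_{i\partial_jQ}|\le Cs^{-m-1}$. Integrating the last two then gives the result, since $\int_s^\infty r^{-m-1}dr=s^{-m}/m$. ∎

### 6.3. Relative energy

Define
$$\mathcal J=E(v)-E(U)-\langle E'(U),w\rangle,$$
$$\mathcal I=S_\lambda(v)-S_\lambda(U)-\langle S'_\lambda(U),w\rangle=\lambda^2\mathcal J+M(w).$$

**Lemma 6.3.** *On $[s_\star,s_1]$ we have $|\mathcal I|\le\frac Cm\,s^{-2m}$.*

*Proof.* Both $E(v)$ and $M(v)$ are constant, and $\lambda_s=-b\lambda$. Hence
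$$\mathcal I_s=-2b\lambda^2\mathcal J-\langle\mathcal Lw,U_s\rangle-(S'_\lambda(U),v_s).$$
We have $-iS'_\lambda(U)=U_s+i\Psi$, and this function is orthogonal to $S'_\lambda(U)$ and to $U$. So (6.1) gives
$$-(S'_\lambda(U),v_s)=\big(-iS'_\lambda(U),\,S'_\lambda(v)+\omega v\big)=\langle\mathcal Lw-R+\omega w,\,U_s+i\Psi\rangle.$$
The terms $\langle\mathcal Lw,U_s\rangle$ cancel, and we are left with
$$\mathcal I_s=-2b\lambda^2\mathcal J+\omega(w,U_s)+\langle\mathcal Lw-R+\omega w,i\Psi\rangle-\langle R,U_s\rangle.$$
We have $|b|\le3/s$ and $\lambda^2|\mathcal J|\le C\|w\|_\lambda^2$. By Lemmas 6.1 and 6.2 and by (6.3), the first three terms are bounded by $Cs^{-2m-1}$.

For the last term, use (2.2) and distinguish $|w|\le|U|/2$ from $|w|>|U|/2$. Where $U\neq0$, this gives
$$|R|\le C\lambda^2\big(|U|^{p-2}|w|^2+\mathbf 1_{p>2}|w|^p\big).$$
By Lemma 6.1 and (2.1), the region $|y|\le(\log s)^2$ contributes at most $Cs^{-1}\|w\|_\lambda^2$. By Hölder's inequality and Lemma 6.1(3), the complement contributes at most $s^{-2m-1}$.

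Thus $|\mathcal I_s|\le Cs^{-2m-1}$. We integrate from $s_1$, where $\mathcal I=0$. ∎

### 6.4. End of the proof of Proposition 2.4

As $s\to\infty$, both $\|U-Q_{\lambda,x_0}\|_\lambda$ and $\|Z[g]-g_{\lambda,x_0}\|$, for $g\in\mathcal G_1$, tend to 0. Lemma 4.3, (2.3), (6.2) and the last two lemmas give
$$c_0\|w\|_\lambda^2\le2\mathcal I+C_0\sum_{g\in\mathcal G_1}a_g^2+o(s^{-2m})\le\Big(\frac Cm+o(1)\Big)s^{-2m}.$$
Here $o(1)\to0$ as $s\to\infty$ for fixed $m$, uniformly in $s_1$ and $A$.

We first choose $m$ so that $C/m\le c_0/8$, and then choose $s_0$ large. Then $\|w\|_\lambda\le\frac12s^{-m}$ on $[s_\star,s_1]$, so $s_\star=s_0$ by continuity. Lemma 6.2 gives $|\vartheta|\le Cs^{1-m}$, and (2.10) follows. ∎

## 7. Solutions at the threshold

### 7.1. Concentration

**Lemma 7.1.** *Suppose that $M(v_n)=M_\star$, $\|\nabla v_n\|\to\infty$ and $\sup E(v_n)<\infty$. Along a subsequence, there are $\lambda_n\to0$, $x_n\in\partial\Omega$ and $\theta_n\in\mathbb R$ such that*
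$$\|e^{-i\theta_n}v_n-Q_{\lambda_n,x_n}\|_{\lambda_n}\to0,\qquad E(v_n)\ge-\frac{\mathfrak a(x_n)}{\lambda_n}-C.$$

*Proof. Step 1: convergence.* Let $\lambda_n=\|\nabla Q\|_+/\|\nabla v_n\|$. By (2.1) and the energy bound, $\lambda_n^2\int F(v_n)$ is bounded below by a positive constant. Extend $v_n$ by reflection and apply the nonvanishing lemma of Lions [10, Lemma I.1] at scale $\lambda_n$. We find $x_n\in\overline\Omega$ such that $\Omega\cap\{|x-x_n|<C\lambda_n\}$ carries a fixed amount of mass.

Along a subsequence, either $\operatorname{dist}(x_n,\partial\Omega)/\lambda_n\to\infty$, or we may take $x_n\in\partial\Omega$. Rescale about $x_n$, rotating in the second case. The domains converge to $\Pi=\mathbb R^d$ or $\Pi=\mathbb R^d_+$, respectively. The extended functions converge weakly in $H^1(\mathbb R^d)$, and almost everywhere, to some $\varphi$ that is nonzero on $\Pi$.

Let $r_n$ be $v_n$ minus the rescaled copy of $\varphi$. Let $M_\Pi$ and $E_\Pi$ be the mass and the energy on $\Pi$, without boundary term. The Brezis–Lieb lemma [2] gives
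$$M_\star=M_\Pi(\varphi)+M(r_n)+o(1),\qquad \lambda_n^2E(v_n)=E_\Pi(\varphi)+\lambda_n^2E(r_n)+o(1).$$
Since $M_\Pi(\varphi)>0$, (3.1) yields $\lambda_n^2E(r_n)\ge c\lambda_n^2\|\nabla r_n\|^2-o(1)$. Weinstein's inequality gives $E_\Pi(\varphi)\ge0$. Hence $E_\Pi(\varphi)=0$ and $\lambda_n\|\nabla r_n\|\to0$.

If $\Pi=\mathbb R^d$, this is impossible, because $M_\Pi(\varphi)\le M_\star$ is then strictly below the ground state mass. So $\Pi=\mathbb R^d_+$, $M_\Pi(\varphi)=M_\star$, and $\varphi$ is an optimizer of (1.4) with $\|\nabla\varphi\|_+=\|\nabla Q\|_+$. Thus $\varphi=e^{i\theta}Q(\cdot-y_0)$ with $y_0\in\partial\mathbb R^d_+$, and $\|r_n\|_{\lambda_n}\to0$. Moving $x_n$ by $O(\lambda_n)$ along $\partial\Omega$ gives the first assertion.

*Step 2: the energy bound.* Minimize $\|e^{-i\theta}v_n-Q_{\lambda,x_*}\|$ over $\theta\in\mathbb R$, $\lambda/\lambda_n\in[\frac12,2]$ and $x_*\in\partial\Omega$ with $|x_*-x_n|\le\lambda_n$. The minimum tends to 0. So minimizers satisfy $\lambda/\lambda_n\to1$, $|x_*-x_n|=o(\lambda_n)$ and $e^{i(\theta-\theta_n)}\to1$. In particular they are interior.

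We relabel the minimizers as $\theta_n,\lambda_n,x_n$. Set $B_n=Q_{\lambda_n,x_n}$ and $w_n=e^{-i\theta_n}v_n-B_n$. Then $\|w_n\|_{\lambda_n}\to0$, and $(w_n,g_{\lambda_n,x_n})=0$ for $g=iQ,\Lambda Q,\partial_jQ$. The mass constraint and Lemma 4.2 give
$$(w_n,B_n)=O(\lambda_n+\|w_n\|^2).$$
We expand $\lambda_n^2E(v_n)=S_{\lambda_n}(B_n+w_n)-M_\star$, using (2.3), Lemma 4.2, and Lemma 4.3 with $\mathcal G_2$. This gives
$$\lambda_n^2E(v_n)\ge-\mathfrak a(x_n)\lambda_n-C\lambda_n^2-C\lambda_n\|w_n\|_{\lambda_n}+\frac{c_0}4\|w_n\|^2_{\lambda_n}\ge-\mathfrak a(x_n)\lambda_n-C\lambda_n^2.\qquad∎$$

*Proof of Theorem 1.2, items 1 and 2.* In Lemma 7.1, the upper bound on the energy forces $\mathfrak a(x_n)\ge-C\lambda_n$. This proves item 2. It also shows that $\{M=M_\star,\ E\le E_0\}$ is bounded in $H^1$ for every $E_0$ when $\mathfrak a_{\max}<0$. The corresponding sets below the threshold are bounded by (3.1). Iterating Proposition 2.1 gives global solutions. ∎

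### 7.2. Lower bound on the speed

*Proof of Theorem 1.2, item 3.* By item 2, $\mathfrak a_{\max}\ge0$. Define a scale $\lambda(v)$ by
$$\lambda(v)^{-2}=\int_\Omega F(v)\Big/\int_{\mathbb R^d_+}F(Q),$$
and set $\lambda(t)=\lambda(u(t))$. This function is continuous. By Lemma 7.1, as $t\to T$ we have $\lambda(t)\|\nabla u(t)\|\to\|\nabla Q\|_+$, and there are $x(t)\in\partial\Omega$ such that
$$\big\||u(t)|-Q_{\lambda(t),x(t)}\big\|\to0. \tag{7.1}$$

Fix $a>a'>\mathfrak a_{\max}$. Lemma 7.1 and a contradiction argument show that $E(v)\ge-a'/\lambda(v)$ whenever $M(v)=M_\star$ and $\lambda(v)$ is small.

Following Banica [1], we apply this to $v=e^{i\tau\psi}u(t)$, where $\psi$ is real and Lipschitz and $\tau\in\mathbb R$. Neither the mass nor $\lambda(v)$ depends on $\tau$, and the energy is a quadratic polynomial in $\tau$. Its discriminant gives
$$\Big|\int\nabla\psi\cdot\operatorname{Im}(\bar u\nabla u)\Big|^2\le2\Big(E(u)+\frac{a'}\lambda\Big)\|u\nabla\psi\|^2\le\frac{2a}\lambda\|u\nabla\psi\|^2$$
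for $t$ near $T$, uniformly in $\psi$. On the other hand,
$$\frac d{dt}\int\psi|u|^2=2\int\nabla\psi\cdot\operatorname{Im}(\bar u\nabla u).$$
Take $\psi=\min(|x-x_*|,r)^2$, so that $|\nabla\psi|^2\le4\psi$. Then $W(t)=\|\psi^{1/2}u(t)\|$ satisfies
$$|W'(t)|\le2\sqrt{2a/\lambda(t)}. \tag{7.2}$$

Fix $k\in(0,1)$ and $\varrho>0$. For $t_1$ near $T$, let $\lambda_1=\lambda(t_1)$, and let $t_2>t_1$ be the first time at which $\lambda(t_2)=k\lambda_1$. Choose $x_*=x(t_2)$ and $r=\varrho\lambda_1$. By (7.1),
$$W(t_2)\le\lambda_1\big(k\|yQ\|_++o(1)\big),\qquad W(t_1)\ge\lambda_1\big(\|\min(|y|,\varrho)Q\|_+-o(1)\big).$$
The second bound holds wherever $x_*$ lies on $\partial\Omega$. Indeed, $Q$ is radially decreasing. By the Hardy–Littlewood rearrangement inequality, $\|\min(|y-y_0|,\varrho)Q\|_+$ is therefore smallest at $y_0=0$ among all $y_0\in\partial\mathbb R^d_+$.

We integrate (7.2) on $[t_1,t_2]$, where $\lambda\ge k\lambda_1$. Since $\varrho$ is arbitrary, as $t_1\to T$,
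$$t_2-t_1\ge(1-o(1))\frac{(1-k)\sqrt k\,\|yQ\|_+}{2\sqrt{2a}}\,\lambda_1^{3/2}.$$
Repeat this from $t_2$ and sum the resulting geometric series. We obtain
$$\liminf_{t\to T}\frac{T-t}{\lambda(t)^{3/2}}\ge\frac{(1-k)\sqrt k}{1-k^{3/2}}\cdot\frac{\|yQ\|_+}{2\sqrt{2a}}.$$
Letting $k\to1$ and $a\to\mathfrak a_{\max}$ gives
$$\limsup_{t\to T}\frac{\lambda(t)^3}{(T-t)^2}\le\frac{18\,\mathfrak a_{\max}}{\|yQ\|_+^2},$$
which is the claim. ∎

*Proof of Corollary 1.3.* At a point $x_0\in\partial\Omega$ farthest from the origin, all principal curvatures are positive. So $\mathfrak a(x_0)>0$ when $\gamma=0$, and Theorems 1.1 and 1.2 give the first statement.

Let $d=2$. Lemma 3.2 gives (1.3) for every $\mathsf A>4/\|Q\|^2_{L^2(\mathbb R^2)}$. If (1.3) held for some $\mathsf A\le4/\|Q\|^2_{L^2(\mathbb R^2)}$, then $E$ would be bounded below on $\{M=M_\star\}$. But by Lemma 4.2, the positive multiple of $Q_{\lambda,x_0}$ with mass $M_\star$ has energy $-\mathfrak a(x_0)/\lambda+O(1)$, which tends to $-\infty$. ∎

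## Appendix A. The dynamical system

We prove Proposition 2.3. Write $q=\delta_\varepsilon X$, with $X=(X_1,X_2,X_3,X_4)$. The constraint $\mathcal E(q)=E^\star\lambda^2$ becomes
$$\mathcal E_2(X)+\varepsilon G(X,\varepsilon)=0,$$
where $G$ is a polynomial. At $X^\star=(2/\alpha,2,0,0)$ we have $\mathcal E_2=0$ and $\partial_{X_2}\mathcal E_2\ne0$. So near $(X^\star,0)$ the constraint defines a smooth function $X_2=\mathsf b(X_1,X_3,X_4,\varepsilon)$, and
$$\mathsf b|_{\varepsilon=0}=\big(2\alpha X_1-8M_\star|X_4|^2/\|yQ\|_+^2\big)^{1/2}.$$

Set $\varepsilon=1/s$, and let a dot denote $s\frac d{ds}$. Since $\eta_2=0$, the equations for $\lambda,\xi,\beta$ become the smooth autonomous system
$$\dot X_3=2X_3+2X_1X_4,\qquad \dot X_1=(2-\mathsf b)X_1,\qquad \dot X_4=(1-\mathsf b)X_4+\varepsilon\tilde G,\qquad \dot\varepsilon=-\varepsilon.$$
The point $(X_3,X_1,X_4,\varepsilon)=(0,2/\alpha,0,0)$ is an equilibrium. The linearization there is triangular, with eigenvalue $2$ on the $X_3$ directions and all other eigenvalues equal to $-1$.

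The local stable manifold is therefore a graph over $(X_1,X_4,\varepsilon)$. In particular it contains an orbit with $\varepsilon>0$. After translating $\log s$, we have $\varepsilon=1/s$ on this orbit. This defines $q(s)$, and $\delta_sq(s)\to X^\star$.

It remains to check the equation for $b$. Along the path, $\frac d{ds}-\mathcal D=(b_s-\mathcal Db)\partial_b$ and $\mathcal E/\lambda^2$ is constant. By (2.8),
$$(b_s-\mathcal Db)\,\partial_b\mathcal E=-(\mathcal D+2b)\mathcal E=O(s^{-K-1}).$$
Since $\partial_b\mathcal E\sim\|yQ\|_+^2/(2s)$, we conclude that $b_s-\mathcal Db=O(s^{-K})$. ∎

## References

[1] V. Banica, Remarks on the blow-up for the Schrödinger equation with critical mass on a plane domain, *Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)* 3 (2004), 139–170.

[2] H. Brezis, E. Lieb, A relation between pointwise convergence of functions and convergence of functionals, *Proc. Amer. Math. Soc.* 88 (1983), 486–490.

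[3] M. Buratti, F. Genoud, V. Georgiev, Asymmetric minimal mass blow-up for the quintic NLS on a star graph, arXiv:2610.13752.

[4] N. Burq, P. Gérard, N. Tzvetkov, Two singular dynamics of the nonlinear Schrödinger equation on a plane domain, *Geom. Funct. Anal.* 13 (2003), 1–19.

[5] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, AMS, 2003.

[6] F. Genoud, S. Le Coz, J. Royer, A minimal mass blow-up solution on a nonlinear quantum star graph, arXiv:2302.09678.

[7] N. Godet, Blow-up in several points for the nonlinear Schrödinger equation on a bounded domain, *Differential Integral Equations* 24 (2011), 505–517.

[8] M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$, *Arch. Rational Mech. Anal.* 105 (1989), 243–266.

[9] S. Le Coz, Y. Martel, P. Raphaël, Minimal mass blow up solutions for a double power nonlinear Schrödinger equation, *Rev. Mat. Iberoam.* 32 (2016), 795–833.

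[10] P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 2, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 1 (1984), 223–283.

[11] N. Matsui, Minimal-mass blow-up solutions for nonlinear Schrödinger equations with an inverse potential, *Nonlinear Anal.* 213 (2021), 112497.

[12] F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity, *Comm. Math. Phys.* 129 (1990), 223–240.

[13] F. Merle, Determination of blow-up solutions with minimal mass for nonlinear Schrödinger equations with critical power, *Duke Math. J.* 69 (1993), 427–454.

[14] W.-M. Ni, I. Takagi, Locating the peaks of least-energy solutions to a semilinear Neumann problem, *Duke Math. J.* 70 (1993), 247–281.

[15] T. Ogawa, T. Ozawa, Trudinger type inequalities and uniqueness of weak solutions for the nonlinear Schrödinger mixed problem, *J. Math. Anal. Appl.* 155 (1991), 531–540.

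[16] B. Pellacci, A. Pistoia, G. Vaira, G. Verzini, Normalized concentrating solutions to nonlinear elliptic problems, arXiv:1910.03961.

[17] F. Planchon, P. Raphaël, Existence and stability of the log-log blow-up dynamics for the $L^2$-critical nonlinear Schrödinger equation in a domain, *Ann. Henri Poincaré* 8 (2007), 1177–1219.

[18] P. Raphaël, J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, *J. Amer. Math. Soc.* 24 (2011), 471–546.

[19] X. Tang, G. Xu, Minimal mass blow-up solutions for the $L^2$-critical NLS with the delta potential for even data in one dimension, *SIAM J. Math. Anal.* 56 (2024), 1727–1769.

[20] M. I. Weinstein, Nonlinear Schrödinger equations and sharp interpolation estimates, *Comm. Math. Phys.* 87 (1983), 567–576.

[21] M. I. Weinstein, Modulational stability of ground states of nonlinear Schrödinger equations, *SIAM J. Math. Anal.* 16 (1985), 472–491.
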